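\documentclass{amsart}
\usepackage{amssymb}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Sp}{\mathbb{S}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\Av}{\operatorname{Av}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{cor}[theorem]{Corollary}

\begin{document}
\title{Uniformly bounded eigenbases of the Laplacian on spheres}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We ask which compact Riemannian manifolds have a uniformly bounded orthonormal
basis of eigenfunctions of the Laplacian. We prove that the round sphere of every
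dimension $n\geq3$ has one, and so do all its smooth quotients. In particular, the
existence of such a basis does not force the metric to be flat. The proof combines
a basis of wave packets with a partition of the great circles into families of
bounded overlap. The two-dimensional sphere remains open.
\end{abstract}

\maketitle

\section{Introduction}

Let $(M,g)$ be a compact Riemannian manifold of dimension $n\geq2$. By an
\emph{eigenbasis} we mean an orthonormal basis $u_1,u_2,\ldots$ of $L^2(M)$
consisting of real solutions of
\[ (\Delta+\lambda_j^2)u_j=0, \]
with Dirichlet or Neumann conditions if there is a boundary. It is known how large
these functions can be: for large $\lambda_j$,
\begin{equation}\label{upper}
\|u_j\|_\infty\leq C\lambda_j^{(n-1)/2}.
\end{equation}
See H\"ormander \cite{Hor} for closed manifolds and Grieser \cite{Gri} for
manifolds with boundary. Zonal harmonics on the sphere show that the exponent
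cannot be lowered. This paper is about the opposite extreme,
\begin{equation}\label{bounded}
\sup_j\|u_j\|_\infty<\infty .
\end{equation}
Such a basis does not concentrate anywhere, since $\int_Eu_j^2\leq C|E|$ for
every $j$ and every measurable set $E$.

The trigonometric bases of flat tori and rectangles satisfy \eqref{bounded}. Toth
and Zelditch \cite{TZ} asked which manifolds have such a basis. For quantum
completely integrable Laplacians they proved, under additional hypotheses, that the
metric must be flat. Whether flatness is necessary in general is listed as open as
recently as \cite[Question 3.8]{EK}. For the sphere, the question is whether there is
a uniformly bounded orthonormal basis of spherical harmonics. Our main result
answers both questions in all dimensions but two.

\begin{theorem}\label{main}
Every closed manifold of constant positive curvature and dimension $n\geq3$ has a
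uniformly bounded eigenbasis. In particular, for each $n\geq3$ there is a constant
$C_n$ such that, for every $k$, the spherical harmonics of degree $k$ on $\Sp^n$
have a real orthonormal basis all of whose elements satisfy $\|u\|_\infty\leq C_n$.
\end{theorem}

\begin{cor}\label{cor}
There are non-flat manifolds with a uniformly bounded eigenbasis in every dimension
$n\geq3$. For $n\geq4$ there are such manifolds with boundary, for both boundary
conditions.
\end{cor}

So the sphere realizes both extremes, \eqref{upper} and \eqref{bounded}, depending
on the choice of basis. Its Laplacian is quantum completely integrable, so the
additional hypotheses in \cite{TZ} cannot simply be dropped. We do not address the
variant of the problem in which \emph{all} normalized eigenfunctions are required
to be bounded. Unbounded multiplicities rule this out
\cite[Proposition 3]{Gri}. Also, our proof does not work for $\Sp^2$; the reason is
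explained at the end of Section \ref{sectubes}.
\medskip

{\em Outline of the proof of Theorem \ref{main}.}
Put $d=n-1$. The harmonics of degree $k$ form a space of dimension $N\approx k^d$.
It is spanned by Gaussian beams, each of height $k^{d/4}$ in a tube of radius
$k^{-1/2}$ around a great circle. Suppose we had an orthonormal basis of such beams,
divided into $k^{d/2}$ classes of $k^{d/2}$ elements, with the tubes in each class
overlapping boundedly. Applying a Fourier matrix to each class would then give a
bounded basis. There are three things to do.

First, the tubes have to be divided into classes. If $n$ is odd, one can use
families modelled on the Hopf fibration. If $n$ is even, every smooth $d$-parameter
family of great circles has a caustic, and we use a discontinuous family instead.
We write one complex parameter of the circle as a number with two large digits, and
we displace the circle in two other directions by these digits. The position of any
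point of the tube then determines the digits, and hence the tube, up to boundedly
many choices.

Second, Gaussian beams are not orthogonal. We cut the space of great circles into
small cells, in which the beams behave like Gaussians on $\R^d$, and transplant a
basis of Wilson type from $L^2(\R^d)$ to each cell. An element of this basis is
concentrated near a bounded number of great circles, and the classes are arranged
to respect this.

Third, the functions so obtained miss thin gaps in the space of great circles, so
they do not span. We show that the great circles through any given point meet the
gaps in a proportion $O(k^{-\delta})$ only. This is small enough to absorb a random
basis of the orthogonal complement into the bounded functions already constructed.
\medskip

{\em Related results.}
Random bases of spherical harmonics were studied by VanderKam \cite{Van} and by
Burq and Lebeau \cite{BL}. They have sup norms of order $\sqrt{\log k}$, and to our
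knowledge this was the best bound available for a complete basis on any sphere of
dimension $n\geq2$.

On odd-dimensional spheres, Ryll and Wojtaszczyk \cite{RW} found one bounded
$L^2$-normalized holomorphic polynomial of each degree. Bourgain constructed
bounded orthonormal bases of the homogeneous holomorphic polynomials on $\Sp^3$
\cite{Bou1} and on $\Sp^5$ \cite{Bou2}. These polynomials span a subspace of
dimension about $\sqrt N$ in the space of all harmonics of degree $k$. Shiffman
\cite{Shi}, and Marzo and Ortega-Cerd\`a \cite{MO}, obtained large bounded
orthonormal systems of holomorphic sections, and \cite{MO} also treats polynomials
of degree at most $k$ on spheres. We take from these two papers the idea of
orthonormalizing peaked functions and then applying a Fourier matrix.

On even-dimensional spheres we know of no earlier unconditional construction even
of a single bounded sequence. Han \cite{Han} used sums of Gaussian beams to reduce
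this problem on $\Sp^2$ to one about the distribution of points, which was studied
by Demeter and Zhang \cite{DZ}.

We borrow two more tools. The bases in Section \ref{secmodel} are forms of the
Wilson and local cosine bases of \cite{DJJ,CM}. The use of Haar matrices to absorb a
few large functions into many bounded ones is due to Olevski\u{\i} \cite{Ole}.
\medskip

{\em Contents of the paper.}
Section \ref{secbasic} derives Corollary \ref{cor} and collects the facts we need
about changes of basis, Gaussian beams and Wilson bases. Section \ref{sectubes}
contains the construction of families with bounded overlap. In Section
\ref{secout} we build an orthonormal system outside the gaps. In Section
\ref{secin} we estimate its complement and finish the proof for the sphere.
Section \ref{secquot} gives the changes needed for quotients.

\section{Basic facts about bounded bases and Gaussian beams}\label{secbasic}

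We give $\Sp^n\subset\R^{n+1}$ its invariant probability measure. Let $\cH$ be the
space of complex spherical harmonics of degree $k$, and $N=\dim\cH\approx k^d$,
where $d=n-1$. It suffices to treat large $k$. Constants $c,C>0$ never depend on
$k$ or on the point $x\in\Sp^n$. A quantity is \emph{negligible} if it is $O(k^{-p})$
for every $p$. Every finite sum below has at most $k^C$ terms, so a sum of negligible
terms is negligible.

The zonal harmonic $Z_x$ is the real function with $u(x)=\ip{u}{Z_x}$ for $u\in\cH$.
If $W$ is a space of real harmonics with orthonormal basis $\omega_j$, put
$K_W(x)=\sum_j\omega_j(x)^2$. This is the squared norm of the projection of $Z_x$ to
$W$, and its integral is $\dim W$. By rotation invariance $\|Z_x\|^2=N$, and
$|\nabla u|\leq k^C\|u\|$ for $u\in\cH$.

\subsection{Products}
The products of the elements of two bounded eigenbases form a bounded eigenbasis of
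the product manifold. So Corollary \ref{cor} follows from Theorem \ref{main}, with
the examples $\Sp^n$ and $\Sp^{n-1}\times[0,1]$.

\subsection{Two changes of basis}

\begin{lemma}\label{lmix}
Suppose that $N'$ real orthonormal functions are divided into at most $P\leq N'/2$
classes, and that $\sum_{f\in\cC}|f(x)|\leq A$ for every class $\cC$ and every $x$.
Then their span has a real orthonormal basis bounded by $6A\sqrt{P/N'}$.
\end{lemma}

\proof
Let $s=\lfloor N'/2P\rfloor\geq N'/4P$. Cut each class into blocks of $s$ functions
and a remainder of fewer than $s$. The remainders together contain at most $N'/2$
functions, so there are at least $P$ blocks. Add each remainder to a different
block. Now every block has $r\geq s$ elements, taken from at most two classes.
Apply to it the orthogonal matrix with entries
$r^{-1/2}(\cos+\sin)(2\pi jl/r)$. The new functions are bounded by $2A\sqrt{2/s}$.
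\qed

\begin{lemma}\label{labsorb}
Let $V\oplus W$ be an orthogonal sum of spaces of real harmonics of degree $k$, of
total dimension $N_0$. Suppose that $V$ has an orthonormal basis bounded by $A$, and
that $K_W\leq\epsilon N_0$ everywhere. Then $V\oplus W$ has an orthonormal basis
bounded by $3A+1+C\sqrt{\epsilon\log k}$.
\end{lemma}

\proof
Assume $r=\dim W\geq1$, and choose an orthonormal basis $\omega_1,\dots,\omega_r$ of
$W$ at random. Each $\omega_j$ is uniformly distributed on the unit sphere of $W$.
So for fixed $x$ the probability that $|\omega_j(x)|>s\sqrt{\epsilon N_0/r}$ is at
most $2e^{-s^2/2}$. By the gradient bound there is a set of $k^C$ points on which
every unit vector of $\cH$ comes within $1$ of its sup norm. Taking
$s=C\sqrt{\log k}$, we find a basis with
\[ \|\omega_j\|_\infty\leq1+C\sqrt{\epsilon N_0\log k/r}. \]

Choose $p\geq0$ with $2^p\leq N_0/r<2^{p+1}$. Since $r(2^p-1)\leq\dim V$, we can
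assign to each $\omega_j$ its own $2^p-1$ elements of the given basis of $V$. To
these $2^p$ functions apply the orthogonal matrix whose columns are the normalized
Haar functions on $2^p$ points, with $\omega_j$ matched to the constant column. Each
new function has the form
\[ 2^{-p/2}\omega_j+\sum_{l=1}^p\pm2^{-l/2}h_l,\qquad \|h_l\|_\infty\leq A . \]
As $2^{-p/2}\leq\min(1,\sqrt{2r/N_0})$, it satisfies the stated bound. The unused
elements of the basis of $V$ are kept as they are.
\qed

\subsection{Gaussian beams}\label{secbeams}
A vector $z\in\C^{n+1}$ whose real and imaginary parts are orthonormal determines an
oriented plane $P_z\subset\R^{n+1}$. Modulo $z\sim e^{i\theta}z$, these vectors form
the manifold $Q$ of oriented great circles, of real dimension $2d$. We give
$Q\subset\C\mathbb{P}^n$ the induced metric and the invariant probability measure
$dz$. Conjugation $z\mapsto\bar z$ reverses orientations. It is an isometry of $Q$
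without fixed points.

Let $\phi_z(x)=c_k(z\cdot x)^k\in\cH$, where the dot product is bilinear and $c_k>0$ is
chosen so that $\|\phi_z\|=1$. We have $|z\cdot x|^2=1-\dist(x,P_z)^2$. It follows that
$c_k\approx k^{d/4}$, and that
\begin{equation}\label{beam}
|\phi_z(x)|\leq Ck^{d/4}\exp\bigl(-\tfrac k2\dist(x,P_z)^2\bigr).
\end{equation}
Since $\cH$ is irreducible under $SO(n+1)$, its inner product is a multiple of the
invariant product $(u,v)\mapsto\bar v(\partial)u$ on homogeneous polynomials. Hence
\begin{equation}\label{inner}
\ip{\phi_z}{\phi_{z'}}=(z\cdot\bar z'/2)^k,\qquad
|\ip{\phi_z}{\phi_{z'}}|\leq e^{-ck\dist(z,z')^2}.
\end{equation}
For $E\subset Q$ let $\Theta_Eu=N\int_E\ip{u}{\phi_z}\phi_z\,dz$. By Schur's lemma
$\Theta_Q$ is the identity, so $0\leq\Theta_E\leq1$. Applying this to $Z_x$ gives
\begin{equation}\label{toeplitz}
\int_Q|\phi_z(x)|^2\,dz=1,\qquad
\|\Theta_EZ_x\|^2\leq N\int_E|\phi_z(x)|^2\,dz .
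\end{equation}

We use the following charts on $Q$. Given $z_0$, choose orthonormal coordinates on
$\R^{n+1}=\R^2\times\R^d$ in which $z_0=\mathbf e_0+i\mathbf e_1$. To $v=a+ib\in\C^d$ we
assign the oriented plane spanned by $\mathbf e_0+a$ and $\mathbf e_1+b$, and we
represent it by the vector $z(v)$ with $z(v)\cdot\bar z_0>0$. All these charts are
congruent, so estimates in them are uniform. For $t\in\R$ put
\[ \pi_t:\C^d\to\R^d,\qquad \pi_tv=\re(e^{-it}v)=a\cos t+b\sin t . \]

\begin{lemma}\label{lchart}
{\rm(a)} For each $x\in\Sp^n$ there are $t\in\R$ and $\xi\in\R^d$ such that
\[ \dist(x,P_{z(v)})\geq\tfrac16|\pi_tv-\xi|\qquad\text{for all }|v|\leq1 . \]
{\rm(b)} Let $\Phi_Y=\phi_{z(Y/\sqrt k)}$. If $|Y|,|Y'|\leq L$ and
$1\leq L\leq k^{1/6}$, then
\[ \ip{\Phi_Y}{\Phi_{Y'}}=\bigl(1+O(L^3k^{-1/2})\bigr)
\exp\bigl(\tfrac12Y\cdot\bar Y'-\tfrac14|Y|^2-\tfrac14|Y'|^2\bigr). \]
\end{lemma}

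\proof
(a) Write $x=(r\cos t,r\sin t,x')$ with $r\geq0$. The linear map
$x\mapsto x'-x_0a-x_1b$ vanishes on $P_{z(v)}$ and has norm at most $2$. So
$\dist(x,P_{z(v)})\geq\frac12|x'-r\pi_tv|$. If $r\geq\frac12$, take $\xi=x'/r$. If
$r<\frac12$, the right side is at least $(\sqrt3-1)/4>\frac16$, and we take $\xi=0$.

(b) The vector $z(v)$ is a multiple of $(\mathbf e_0+a)+\theta(\mathbf e_1+b)$, where
$z\cdot z=0$ forces $\theta=i+O(|v|^2)$. Therefore
$z(v)=(1+|u|^2/2)^{-1/2}(z_0+u)$, with $u\cdot\bar z_0=0$ and $u=v+O(|v|^2)$. Insert
this in \eqref{inner} and expand the logarithm.
\qed

\medskip
Write $d=2m+\nu$ with $\nu\in\{0,1\}$. Since $n\geq3$, we have $m\geq1$. Write
points of $\C^d$ as $Y=(w,y)\in\C^\nu\times\C^{2m}$, and introduce the unitary
coordinates
\[ \zeta_j=(y_{2j-1}+iy_{2j})/\sqrt2,\qquad \zeta'_j=(y_{2j-1}-iy_{2j})/\sqrt2,
\qquad j=1,\dots,m. \]
If we identify $\R^{2m}$ with $\C^m$ by pairing consecutive coordinates, then
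\begin{equation}\label{hopf}
\pi_t(w,y)=\Bigl(\re(e^{-it}w),\ \frac{e^{-it}\zeta+e^{it}\bar\zeta'}{\sqrt2}\Bigr).
\end{equation}

\subsection{The flat model}\label{secmodel}
For $Y\in\C^d$ write $(w,\zeta,\zeta')=q+ip$ with $q,p\in\R^d$. Define on $L^2(\R^d)$
\[ \tau(Y)f(s)=e^{ip\cdot(s-q/2)}f(s-q),\qquad
G_Y=\tau(Y)\bigl(\pi^{-d/4}e^{-|s|^2/2}\bigr). \]
We use $\tau$ in the same sense in fewer variables. A Gaussian integral shows that
$\ip{G_Y}{G_{Y'}}$ is the exponential in Lemma \ref{lchart}(b). Its modulus is
$e^{-|Y-Y'|^2/4}$. Let $dY$ be $(2\pi)^{-d}$ times Lebesgue measure, and put
\[ SF=\int F(Y)G_Y\,dY . \]
The map $f\mapsto\ip{f}{G_Y}$ is an isometry into $L^2(dY)$, and $S$ is its adjoint
\cite[Chapter 1]{Fol}. So $\|S\|=1$ and $f=\int\ip{f}{G_Y}G_Y\,dY$. Also, for Schwartz
functions $f,f'$ the product $\ip{\tau(Y)f}{\tau(Y')f'}$ decreases rapidly in
$|Y-Y'|$.

By a \emph{real basis} of a complex Hilbert space we mean an orthonormal basis of the
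underlying real space, with inner product $\re\ip{\cdot}{\cdot}$. Fix a real
$\beta\in C_0^\infty(-\frac12,\frac32)$ with $\beta(1-s)=\beta(s)$ and with
$\beta(s)^2+\beta(-s)^2=1$ for $|s|\leq\frac12$. Let
$\Lambda=\Z+i\pi(\Z+\frac12)$ and $\Lambda_+=\{a\in\Lambda:\im a>0\}$. For
$a=j+i\pi(l+\frac12)$ put
\[ \chi_a(s)=\beta(s-j)E_l(s-j),\qquad E_l(s)=e^{i\pi(l+1/2)s}. \]
Up to a factor of modulus one, $\chi_a$ is $\tau(a)\beta$.

\begin{lemma}\label{lwilson}
The functions $\chi_a$, $a\in\Lambda$, form a real basis of $L^2(\R)$. The functions
$h_a=(\chi_a+\chi_{\bar a})/\sqrt2$, $a\in\Lambda_+$, form an orthonormal basis of
$L^2(\R)$ over $\C$.
\end{lemma}

\proof
The $E_l$ form a real basis of $L^2(0,1)$. Indeed, they are orthonormal for the real
inner product. For completeness, extend a function by $F(-s)=\overline{F(s)}$ and use
that the $E_l$ are complete in $L^2(-1,1)$. Now for $j\in\Z$ and $0<s<\frac12$ define
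\[ Uf(j\pm s)=\beta(s)f(j\pm s)\pm\beta(-s)\overline{f(j\mp s)} . \]
Then $U$ is a real orthogonal transformation of $L^2(\R)$. From
$E_l(-s)=\overline{E_l(s)}$ and $E_l(1+s)=-\overline{E_l(1-s)}$ we get
\[ \re\ip{f}{\chi_a}=\re\int_j^{j+1}Uf(s)\overline{E_l(s-j)}\,ds . \]
This proves the first claim. Since $\overline{\chi_a}=\chi_{\bar a}$, the $h_a$ form an
orthonormal basis of the real-valued functions, which gives the second.
\qed

\section{Families of great circles with bounded overlap}\label{sectubes}

Call a family of points $Y\in\C^d$ \emph{sparse} if, for every $t\in\R$ and
$\xi\in\R^d$, at most $C$ of its members satisfy $|\pi_tY-\xi|\leq1$. Then at most
$Cr^d$ of them satisfy $|\pi_tY-\xi|\leq r$, for $r\geq1$. So a sparse family satisfies
\begin{equation}\label{sparse}
\sum_Y(1+|\pi_tY-\xi|)^{-d-1}\leq C .
\end{equation}
By Lemma \ref{lchart}(a), the great circles in a sparse family have tubes of bounded
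overlap. The next lemma is the geometric core of the proof.

\begin{lemma}\label{lcolor}
Let $d\geq2$ and $\rho_1,\rho_2\geq1$, with $\rho_1\leq\rho_2^2$. Consider a family of
points $(w,y)\in\C^\nu\times\C^{2m}$ with $|w|\leq C_0\rho_1$ and $|y|\leq C_0\rho_2$,
of which at most $C_0$ lie in any unit ball. It can be divided into at most
$C\rho_1^\nu\rho_2^{2m}$ sparse classes. The constants depend only on $d$ and $C_0$.
\end{lemma}

\proof
Rounding moves each point by $O(1)$ and has bounded multiplicity. So we may assume
that the points are distinct and that $w$ and the $y_j$ are Gaussian integers. The
map $\pi_t$ acts on each coordinate separately, so a product of sparse sets is
sparse. It is therefore enough to treat $d=2$ and $d=3$.

\emph{The case $d=2$.} Divide the points according to the value of $y_1-iy_2$. This
gives $O(\rho_2^2)$ classes. Within a class, \eqref{hopf} shows that knowing $\pi_ty$
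up to $O(1)$ determines $y_1+iy_2$ up to $O(1)$. So each class is sparse.

\emph{The case $d=3$.} Let $J=\lceil\sqrt{\rho_1}\,\rceil\leq2\rho_2$. For each $w$
choose Gaussian integers $w_1,w_2$ with
\[ w=Jw_1+w_2,\qquad |w_1|,|w_2|\leq CJ . \]
Put
\[ \tilde y_j=y_j+iw_j\quad(j=1,2),\qquad
\theta=\tilde y_1+i\tilde y_2,\qquad \theta'=\tilde y_1-i\tilde y_2 . \]
The point $(w,y)$ is determined by $(\theta,\theta',w_1,w_2)$. Divide the points
according to the value of $\theta'$ and the residue of $\theta$ modulo $J\Z[i]$. This
gives $O(\rho_2^2J^2)=O(\rho_1\rho_2^2)$ classes. We have
\begin{align}
\pi_tw&=J\re(e^{-it}w_1)+\re(e^{-it}w_2),\label{dec1}\\
\pi_ty_1+i\pi_ty_2&=\tfrac12(e^{-it}\theta+e^{it}\bar\theta')
+\im(e^{-it}w_1)+i\im(e^{-it}w_2).\label{dec2}
\end{align}
Fix $t$ and a class, and suppose that the left sides are known up to $O(1)$. We
recover the point in three steps.

The last two terms of \eqref{dec2} are $O(J)$, so $\theta$ is known up to $O(J)$. As its
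residue is prescribed, there are $O(1)$ choices for $\theta$. Fix one. Then
\eqref{dec2} gives both $\im(e^{-it}w_1)$ and $\im(e^{-it}w_2)$ up to $O(1)$.

Dividing \eqref{dec1} by $J$ gives $\re(e^{-it}w_1)$ up to $O(1)$. So there are $O(1)$
choices for $w_1$. Fix one.

Now \eqref{dec1} gives $\re(e^{-it}w_2)$ up to $O(1)$, which leaves $O(1)$ choices for
$w_2$. Hence the class is sparse.
\qed

\medskip
\noindent{\bf Remark:}
For even $d$ the classes lie in translates of the subspace $\zeta'=0$, which is
tangent to a Hopf fibration. For odd $d$ no subspace of real dimension $d$ can
serve: since $\pi_{t+\pi}=-\pi_t$, the determinant of $\pi_t$ on it vanishes for some
$t$. The case $d=3$ above avoids this by storing the imaginary parts of the two
digits of $w$ in two other coordinates. For $d=1$ there are no other coordinates. The
lemma would then give about $\rho$ points in a disc of radius $\rho$, with boundedly
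many in every strip of width one. This is a problem of the kind studied in
\cite{Han,DZ}, and we do not know whether such sets exist.

\section{The basis outside the gaps}\label{secout}

In this section and the next, $M=\Sp^n$. We use three scales,
\[ T=k^{1/(100d)},\qquad R=T^2,\qquad L=T^4 . \]
They satisfy $L=(L/R)^2$ and $L^{4d+3}k^{-1/2}\leq k^{-1/4}$.

\subsection{Cells}
Choose a maximal $c_0Lk^{-1/2}$-separated set $z_1,z_2,\ldots$ in $Q$, and at each
$z_i$ a chart as in Section \ref{secbeams}. Write $\kappa_i(Y)=z(Y/\sqrt k)$ for the
rescaled chart and $\Phi^i_Y=\phi_{\kappa_i(Y)}$. If $c_0$ is small, the sets
$U_i=\kappa_i(\{|Y|<L\})$ cover $Q$. For large $k$, $U_i$ is disjoint from its conjugate
$\bar U_i$. (A bar over a subset of $Q$ always denotes conjugation.) Put
\[ \Omega_i=U_i\setminus\bigcup_{j<i}(U_j\cup\bar U_j),\qquad
D_i(r)=\{Y:\ \kappa_i(B(Y,r))\subset\Omega_i\}. \]
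The sets $\Omega_i$ and $\bar\Omega_i$ form a partition of $Q$.

By \eqref{beam} and Lemma \ref{lchart}(a), for each $x$ and $i$ there are $t,\xi$ such that
\begin{equation}\label{tube}
|\Phi^i_Y(x)|\leq Ck^{d/4}e^{-|\pi_tY-\xi|^2/72}\qquad\text{for }|Y|\leq2L .
\end{equation}
Say that $i$ is \emph{near} $x$ if $\dist(x,P_{z_i})\leq C_1Lk^{-1/2}$. We fix $C_1$ so
large that $\Phi^i_Y(x)$ is negligible for $|Y|\leq2L$ whenever $i$ is not near $x$.
This is possible by \eqref{beam}.

\begin{lemma}\label{lcells}
The indices $i$ can be divided into at most $C(\sqrt k/L)^d$ classes, such that each
class contains at most $C$ indices near any given $x$.
\end{lemma}

\proof
Cover $Q$ by a fixed finite number of sets $\{z(v):|v|\leq1\}$, and assign each $z_i$
to one that contains it. In each of these charts write $z_i=z(v_i)$, and apply Lemma
\ref{lcolor} to the points $\sqrt k\,v_i/L$, with $\rho_1=\rho_2=\sqrt k/L$. By Lemma
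\ref{lchart}(a), the points whose index is near $x$ are mapped by a single $\pi_t$ into
a ball of radius $6C_1$.
\qed

\medskip
For $F\in L^2(D_i(T))$ define $S_iF=\int F(Y)\Phi^i_Y\,dY\in\cH$. Lemma
\ref{lchart}(b) and Schur's test give
\begin{equation}\label{transfer}
|\ip{S_iF}{S_iF'}-\ip{SF}{SF'}|\leq CL^3k^{-1/2}\|F\|\|F'\| .
\end{equation}
The set $\kappa_i(D_i(T))$ has distance at least $cTk^{-1/2}$ from the complement of
$\Omega_i$. So by \eqref{inner}, for unit vectors $F\in L^2(D_i(T))$ and
$F'\in L^2(D_j(T))$,
\begin{equation}\label{apart}
\ip{S_iF}{\overline{S_jF'}}\ \text{ is negligible, and so is }\
\ip{S_iF}{S_jF'}\ \text{ if }i\neq j .
\end{equation}

\subsection{Wave packets}
From now on points of $\C^d$ are written in the coordinates $(w,\zeta,\zeta')$. On
$\C^{2m}$ let $|\cdot|_\infty$ be the largest absolute value of the $4m$ real
coordinates.

An \emph{index} is a triple $\alpha=(a_0,b,a)$, with $b\in2R\,\Z[i]^{2m}$,
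$a\in\Lambda_+^{2m}$ and $a_0$ as follows. If $\nu=1$, then $a_0\in\Lambda$. If $\nu=0$,
then $a_0\in\{1,i\}$, the symbol $\chi_{a_0}$ stands for the scalar $a_0$, and $a_0$ is
omitted from points of $\C^d$. Put
\[ g_\alpha=\chi_{a_0}\otimes\tau(b)(h_{a_1}\otimes\dots\otimes h_{a_{2m}}). \]
By Lemma \ref{lwilson}, for each fixed $b$ the $g_\alpha$ form a real basis of
$L^2(\R^d)$. Let $\sigma$ run over the $4^m$ maps of $\C^{2m}$ that conjugate some of the
coordinates. The points
\[ c_{\alpha,\sigma}=(a_0,b+\sigma a) \]
are the \emph{centers} of $\alpha$. The function $g_\alpha$ is a linear combination, with
bounded coefficients, of the functions $\tau(c_{\alpha,\sigma})\beta^{\otimes d}$. Hence,
for every $p$,
\begin{equation}\label{decay}
|\ip{g_\alpha}{G_Y}|\leq C_p\sum_\sigma(1+|Y-c_{\alpha,\sigma}|)^{-p}.
\end{equation}

Let $\cA$ be the set of indices with $|a|_\infty\leq R-T$ whose centers all satisfy
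$|Y|\leq L$. It has at most $CL^{2d}$ elements. Two indices in $\cA$ with different $b$
have centers at least $2T$ apart. Therefore
\begin{equation}\label{almost}
\re\ip{g_\alpha}{g_{\alpha'}}-\delta_{\alpha\alpha'}\ \text{ is negligible for }
\alpha,\alpha'\in\cA .
\end{equation}

\begin{lemma}\label{lpackets}
The set $\cA$ can be divided into at most $CL^d$ classes such that, for each class
$\cC$ and each $\sigma$, the family $(c_{\alpha,\sigma})_{\alpha\in\cC}$ is sparse.
\end{lemma}

\proof
Apply Lemma \ref{lcolor} to the points $(a_0,b/R)$, one for each pair $(a_0,b)$ that
occurs, with $\rho_1=L$ and $\rho_2=L/R$. This divides the pairs into
$O(L^\nu(L/R)^{2m})$ classes. Write $a=(a',a'')$ for the $\zeta$ and $\zeta'$ parts of
$a$, and divide further according to the value of $a''$. There are $O(R^{2m})$ such
values, so the total number of classes is $O(L^d)$.

Fix a class, $\sigma$ and $t$, and suppose that $\pi_tc_{\alpha,\sigma}$ is known up to
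$O(1)$. Since $|a|\leq CR$, formula \eqref{hopf} shows that $\pi_t(a_0,b/R)$ is known up
to $O(1)$. This leaves $O(1)$ choices for $(a_0,b)$. For each of them the
$\zeta'$-coordinate of $c_{\alpha,\sigma}$ is prescribed, so \eqref{hopf} gives its
$\zeta$-coordinate up to $O(1)$. This leaves $O(1)$ choices for $a'$.
\qed

\medskip
Let $\cA_i$ be the set of $\alpha\in\cA$ whose centers all lie in $D_i(2T)$. For
$\alpha\in\cA_i$ put
\[ F_{i,\alpha}(Y)=\ip{g_\alpha}{G_Y}1_{D_i(T)}(Y),\qquad
f_{i,\alpha}=\sqrt2\,\re S_iF_{i,\alpha}. \]
Then $\|F_{i,\alpha}\|\leq1$, and by \eqref{decay}
\begin{equation}\label{recover}
\|SF_{i,\alpha}-g_\alpha\|\ \text{ is negligible.}
\end{equation}
Let $V$ be the real span of all the $f_{i,\alpha}$.

\begin{proposition}\label{pout}
The space $V$ has an orthonormal basis which can be divided into at most $Ck^{d/2}$
classes, with $\sum_{f\in\cC}|f(x)|\leq Ck^{d/4}$ for every class $\cC$ and every $x$.
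\end{proposition}

\proof
Classify the pairs $(i,\alpha)$ by the class of $i$ in Lemma \ref{lcells} and the class
of $\alpha$ in Lemma \ref{lpackets}. This gives $O(k^{d/2})$ classes. Fix $x$. By
\eqref{tube}, and \eqref{decay} with $p=3d+2$,
\begin{equation}\label{pointwise}
|f_{i,\alpha}(x)|\leq Ck^{d/4}\sum_\sigma(1+|\pi_tc_{\alpha,\sigma}-\xi|)^{-d-1},
\end{equation}
where $t,\xi$ depend only on $x$ and $i$. If $i$ is not near $x$, then $f_{i,\alpha}(x)$ is
negligible. A class involves at most $C$ indices $i$ near $x$, and for each of these we
sum \eqref{pointwise} over $\alpha$ using \eqref{sparse}. Thus
\begin{equation}\label{classsum}
\sum_{(i,\alpha)\in\cC}|f_{i,\alpha}(x)|\leq Ck^{d/4}.
\end{equation}

It remains to orthonormalize. For $\psi,\psi'\in\cH$ we have
\[ \ip{\sqrt2\re\psi}{\sqrt2\re\psi'}=\re\ip{\psi}{\psi'}+\re\ip{\psi}{\bar\psi'} . \]
So \eqref{transfer}, \eqref{apart}, \eqref{almost} and \eqref{recover} show that the Gram
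matrix of the $f_{i,\alpha}$ is $I+\mathsf E+\mathsf E'$. Here $\mathsf E$ is block
diagonal with respect to $i$, with entries $O(L^3k^{-1/2})$, and $\mathsf E'$ has
negligible entries. The absolute row sums of $\mathsf E$ are at most
$\eta=CL^{2d+3}k^{-1/2}$. Expanding in a power series gives
\[ (I+\mathsf E+\mathsf E')^{-1/2}=I+\mathsf F+\mathsf F', \]
where $\mathsf F=(I+\mathsf E)^{-1/2}-I$ is block diagonal with absolute row sums
$O(\eta)$, and $\mathsf F'$ has negligible entries.

Applying this matrix to the $f_{i,\alpha}$ gives an orthonormal basis
$\tilde f_{i,\alpha}$ of $V$. The difference $\tilde f_{i,\alpha}(x)-f_{i,\alpha}(x)$ is
$O(\eta k^{d/4})$ if $i$ is near $x$, and negligible otherwise. A class contains
$O(L^{2d})$ pairs with $i$ near $x$, and $L^{2d}\eta\leq Ck^{-1/4}$. So \eqref{classsum}
holds for the $\tilde f_{i,\alpha}$ as well.
\qed

\section{Estimates in the gaps}\label{secin}

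Let $W$ be the orthogonal complement of $V$ in the space of real harmonics of degree
$k$. We have to show that $K_W$ is small at every point.

Put $C_2=4\sqrt m+3$. Let $\cG_i$ be the set of $Y=(w,\zeta,\zeta')\in D_i(C_2R)$ such that
\begin{equation}\label{good}
|(\zeta,\zeta')-b|_\infty\leq R-2T\quad\text{for some }b\in2R\,\Z[i]^{2m}.
\end{equation}
The \emph{gaps} are the set $X\subset Q$ of points which lie in none of the sets
$\kappa_i(\cG_i)$ or their conjugates.

\begin{lemma}\label{lgap}
For every $x$ we have $\int_X|\phi_z(x)|^2\,dz\leq C/T$.
\end{lemma}

\proof
Suppose that $\kappa_i(Y)\in\Omega_i$ and $Y\notin D_i(C_2R)$. Then $\kappa_i(B(Y,C_2R))$
meets the boundary of some $U_j$ or $\bar U_j$. It follows that $X$ is covered by the
sets $\kappa_j(X_0)$ and their conjugates. Here $X_0$ is the part of the ball $|Y|\leq2L$
formed by
\begin{itemize}
\item the shell $\bigl||Y|-L\bigr|\leq CR$, and
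\item the slabs in which some real coordinate of $(\zeta,\zeta')$ is within $2T$ of
$R+2R\Z$.
\end{itemize}

Consider any fibre of $\pi_t$. It is an affine plane of real dimension $d\geq2$. It
meets the shell in a set $\{r_1\leq|s|\leq r_2\}$ with $r_2\leq2L$ and
$r_2^2-r_1^2\leq CLR$, which has volume at most $CL^{d-1}R$. By \eqref{hopf}, the
directions of the fibre satisfy $\zeta'=-e^{2it}\bar\zeta$ with $\zeta$ arbitrary. So each
real coordinate of $(\zeta,\zeta')$ has gradient of length $1/\sqrt2$ on the fibre.
Hence each of the $O(L/R)$ slabs meets it in volume at most $CL^{d-1}T$. Altogether, the
fibre meets $X_0$ in volume at most
\[ CL^d(R/L+T/R)\leq CL^d/T . \]

In the chart $\kappa_j$ we have $dz\approx k^{-d}dY$. So \eqref{tube} and Fubini's theorem
give
\[ \int_{\kappa_j(X_0)}|\phi_z(x)|^2\,dz\leq Ck^{-d/2}L^d/T . \]
By Lemma \ref{lcells} at most $C(\sqrt k/L)^d$ indices $j$ are near $x$, and the others
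contribute a negligible amount. The conjugate sets contribute the same, since
$|\phi_{\bar z}|=|\phi_z|$.
\qed

\medskip
Regard $\cH$ as a real Hilbert space, and let $\Pi$ be its orthogonal projection onto $W$.
Then $\Pi\bar u=\Pi u$, and so $\Pi S_iF_{i,\alpha}=0$.

\begin{lemma}\label{lbulk}
For any functions $F_i\in L^2(\cG_i)$,
\[ \Bigl\|\Pi\sum_iS_iF_i\Bigr\|^2\leq Ck^{-1/4}\sum_i\|F_i\|^2 . \]
\end{lemma}

\proof
Fix $i$, and write $F_i=\sum_bF_b$ according to the value of $b$ in \eqref{good}. Expand
$SF_b$ in the real basis of the $g_\alpha$ with this $b$. This gives real coefficients
$s_\alpha$ with
\[ SF_i=\sum_\alpha s_\alpha g_\alpha,\qquad\sum_\alpha s_\alpha^2\leq\|F_i\|^2 . \]

We claim that if $\alpha=(a_0,b,a)\notin\cA_i$, then every center of $\alpha$ has distance
at least $T$ from the set on which $F_b$ lives. If $|a|_\infty>R-T$, this is clear from
\eqref{good}. Otherwise some center $c$ lies outside $D_i(2T)$, and all the centers are
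within $4\sqrt m\,R$ of $c$. If one of them were within $T$ of a point
$Y\in D_i(C_2R)$, we would have $B(c,2T)\subset B(Y,C_2R)$, a contradiction. By the claim
and \eqref{decay}, $\sum_{\alpha\notin\cA_i}|s_\alpha|$ is a negligible multiple of
$\|F_i\|$.

Now put
\[ F_i'=F_i-\sum_{\alpha\in\cA_i}s_\alpha F_{i,\alpha}\in L^2(D_i(T)). \]
Then $\Pi S_iF_i=\Pi S_iF_i'$, and $\|F_i'\|\leq CL^d\|F_i\|$ because $\cA_i$ has
$O(L^{2d})$ elements. By \eqref{recover}, $\|SF_i'\|$ is a negligible multiple of
$\|F_i\|$. Hence \eqref{transfer} gives
\[ \|S_iF_i'\|^2\leq CL^{2d+3}k^{-1/2}\|F_i\|^2\leq Ck^{-1/4}\|F_i\|^2 . \]
By \eqref{apart}, the functions $S_iF_i'$ for different $i$ are orthogonal up to
negligible errors. Summing over $i$ proves the lemma.
\qed

\begin{proposition}\label{pin}
For every $x$ we have $K_W(x)\leq CN/T$.
\end{proposition}

\proof
Let $E=\bigcup_i\kappa_i(\cG_i)$. The sets $E$, $\bar E$ and $X$ partition $Q$, and $Z_x$ is
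real, so
\[ Z_x=\Theta_EZ_x+\overline{\Theta_EZ_x}+\Theta_XZ_x . \]
By \eqref{toeplitz} and Lemma \ref{lgap}, $\|\Theta_XZ_x\|^2\leq CN/T$. Write
$dz=j(Y)\,dY$ in the charts $\kappa_i$, with $j\approx k^{-d}$. Then
$\Theta_EZ_x=\sum_iS_iF_i$, where
\[ F_i(Y)=Nj(Y)\overline{\Phi^i_Y(x)}\,1_{\cG_i}(Y). \]
By \eqref{toeplitz},
\[ \sum_i\|F_i\|^2\leq CN^2k^{-d}\int_Q|\phi_z(x)|^2\,dz\leq CN . \]
So Lemma \ref{lbulk} gives $\|\Pi\Theta_EZ_x\|^2\leq CNk^{-1/4}$. The conjugate term has the
same projection. Since $K_W(x)=\|\Pi Z_x\|^2$, the proposition follows.
\qed

\medskip
We can now prove Theorem \ref{main} for the sphere. Integrating Proposition \ref{pin}
gives $\dim W\leq CN/T$, so $\dim V\geq N/2$ for large $k$. By Proposition \ref{pout} and
Lemma \ref{lmix}, $V$ has an orthonormal basis bounded by
\[ Ck^{d/4}\bigl(k^{d/2}/k^d\bigr)^{1/2}=C . \]
Apply Lemma \ref{labsorb} with $\epsilon=C/T$. Since $T^{-1}\log k\to0$, we obtain a real
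orthonormal basis of all harmonics of degree $k$, with a bound independent of $k$.

\section{Quotients of the sphere}\label{secquot}

After scaling, each component of a closed manifold of constant positive curvature is
$\Sp^n/\Gamma$, where $\Gamma\subset O(n+1)$ is a finite group acting freely on $\Sp^n$. Its
real eigenspaces are the spaces $\cH_0$ of real $\Gamma$-invariant harmonics of degree
$k$. If $-I\in\Gamma$, then $\cH_0=0$ for odd $k$, and we assume that $k$ is even. Constants
may now depend on $\Gamma$.

The proof above used the group of order two generated by conjugation. We replace it by
\[ \hat\Gamma=\bigl(\Gamma/(\Gamma\cap\{\pm I\})\bigr)\times\Z/2, \]
where the second factor acts by conjugation. This group acts isometrically on $Q$ and
on the real Hilbert space $\cH$. The average $\Av$ over $\hat\Gamma$ is the orthogonal
projection of $\cH$ onto $\cH_0$. We need two geometric facts.

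(i) The elements of $\hat\Gamma$ that involve conjugation have no fixed points in $Q$.
Indeed, an element of $\Gamma$ that reversed the orientation of an invariant plane would
fix a unit vector.

(ii) If $\gamma\in\Gamma$ and $\gamma\neq\pm I$, then $x$ and $\gamma x$ are linearly
independent for all $x\in\Sp^n$. Indeed, $\gamma x=x$ is excluded, and $\gamma x=-x$ would
make $\gamma$ an involution without fixed vectors, hence $-I$. By compactness it follows
that the set of $z$ for which both $x$ and $\gamma x$ are within $r$ of $P_z$ lies in two
balls of radius $Cr$ in $Q$, whose centers do not depend on $r$.

For such $\gamma$, (ii) and \eqref{beam} give
\[ |Z_x(\gamma x)|\leq N\int_Q|\phi_z(x)\phi_z(\gamma x)|\,dz\leq Ck^{d/2}. \]
Therefore $\dim\cH_0=|\Gamma|^{-1}\sum_{\gamma\in\Gamma}\int Z_x(\gamma x)\,dx\approx N$.

Discard every index $i$ for which $U_i$ meets $\gamma U_i$ for some $\gamma\neq1$ in
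$\hat\Gamma$. For large $k$, by (i), such a $\gamma$ comes from $\Gamma\setminus\{\pm I\}$. If a
discarded $i$ is near $x$, then both $x$ and $\gamma x$ are within $CLk^{-1/2}$ of $P_{z_i}$.
By (ii) there are only $O(1)$ such indices. So by \eqref{tube}, the integral of
$|\phi_z(x)|^2$ over all discarded $U_i$ is at most $Ck^{-d/2}L^d\leq C/T$. For the remaining
indices put
\[ \Omega_i=U_i\setminus\bigcup_{j<i}\hat\Gamma U_j,\qquad
f_{i,\alpha}=|\hat\Gamma|^{1/2}\Av S_iF_{i,\alpha}, \]
where $j$ also runs over the remaining indices, and $D_i(r)$, $\cA_i$, $F_{i,\alpha}$ are
defined from $\Omega_i$ as before. The sets $\gamma\Omega_i$ are pairwise disjoint, and they
cover $Q$ apart from the discarded $U_i$.

By this disjointness, $\ip{S_iF}{\gamma S_jF'}$ is negligible unless $i=j$ and $\gamma=1$.
This replaces \eqref{apart}, and the Gram matrix of the $f_{i,\alpha}$ has the same form as
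before. The value $|f_{i,\alpha}(x)|$ is at most a constant times the sum of
$|S_iF_{i,\alpha}|$ over the orbit $\Gamma x$. So the proof of Proposition \ref{pout} applies,
with `near $x$' meaning near some point of this orbit.

Let $W$ be the complement of $V$ in $\cH_0$, and let $X$ be the complement of
$\hat\Gamma E$ in $Q$. Then $X$ is covered by the discarded $U_i$ and the translates of the
sets $\kappa_j(X_0)$. So Lemma \ref{lgap} still holds, by its proof applied at the points of
$\Gamma x$. We have $\Pi\gamma=\Pi$ for $\gamma\in\hat\Gamma$, and again
$\Pi S_iF_{i,\alpha}=0$, so Lemma \ref{lbulk} is unchanged. Finally,
\[ Z_x=\sum_{\gamma\in\hat\Gamma}\gamma\,\Theta_EZ_{\gamma^{-1}x}+\Theta_XZ_x, \]
where conjugation acts trivially on $x$. Each term is estimated as in Proposition
\ref{pin}, so $K_W\leq CN/T$. Since $\dim\cH_0\approx N$, Lemmas \ref{lmix} and \ref{labsorb}
give a bounded orthonormal basis of $\cH_0$ as before. This completes the proof of
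Theorem \ref{main}.

\begin{thebibliography}{99}

\bibitem{Bou1} J.~Bourgain, \emph{Applications of the spaces of homogeneous polynomials to
some problems on the ball algebra}, Proc. Amer. Math. Soc. 93 (1985), 277--283.

\bibitem{Bou2} J.~Bourgain, \emph{On uniformly bounded bases in spaces of holomorphic
functions}, Amer. J. Math. 138 (2016), 571--584.

\bibitem{BL} N.~Burq and G.~Lebeau, \emph{Injections de Sobolev probabilistes et
applications}, Ann. Sci. \'Ec. Norm. Sup\'er. 46 (2013), 917--962.

\bibitem{CM} R.~Coifman and Y.~Meyer, \emph{Remarques sur l'analyse de Fourier \`a
fen\^etre}, C. R. Acad. Sci. Paris 312 (1991), 259--261.

\bibitem{DJJ} I.~Daubechies, S.~Jaffard and J.-L.~Journ\'e, \emph{A simple Wilson
orthonormal basis with exponential decay}, SIAM J. Math. Anal. 22 (1991), 554--572.

\bibitem{DZ} C.~Demeter and R.~Zhang, \emph{On the $N$-set occupancy problem}, preprint,
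2024.

\bibitem{EK} Y.~El Kaouni, \emph{Beurling--Selberg approximation on Riemannian manifolds
and effective Sato--Tate equidistribution for moving families}, arXiv:2610.42022.

\bibitem{Fol} G.~B.~Folland, \emph{Harmonic analysis in phase space}, Princeton University
Press, 1989.

\bibitem{Gri} D.~Grieser, \emph{Uniform bounds for eigenfunctions of the Laplacian on
manifolds with boundary}, Comm. Partial Differential Equations 27 (2002), 1283--1299.

\bibitem{Han} X.~Han, \emph{Uniformly bounded spherical harmonics and quantum ergodicity on
$\Sp^2$}, preprint, 2022.

\bibitem{Hor} L.~H\"ormander, \emph{The spectral function of an elliptic operator}, Acta
Math. 121 (1968), 193--218.

\bibitem{MO} J.~Marzo and J.~Ortega-Cerd\`a, \emph{Uniformly bounded orthonormal polynomials
on the sphere}, Bull. Lond. Math. Soc. 47 (2015), 883--891.

\bibitem{Ole} A.~M.~Olevski\u{\i}, \emph{Fourier series with respect to general orthogonal
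systems}, Springer, 1975.

\bibitem{RW} J.~Ryll and P.~Wojtaszczyk, \emph{On homogeneous polynomials on a complex
ball}, Trans. Amer. Math. Soc. 276 (1983), 107--116.

\bibitem{Shi} B.~Shiffman, \emph{Uniformly bounded orthonormal sections of positive line
bundles on complex manifolds}, Contemp. Math. 644 (2015), 227--240.

\bibitem{TZ} J.~Toth and S.~Zelditch, \emph{Riemannian manifolds with uniformly bounded
eigenfunctions}, Duke Math. J. 111 (2002), 97--132.

\bibitem{Van} J.~VanderKam, \emph{$L^\infty$ norms and quantum ergodicity on the sphere},
Internat. Math. Res. Notices (1997), 329--347.

\end{thebibliography}

\end{document}
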